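\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}

\begin{document}

\title[Generic regularity for the thin one-phase problem]{Generic regularity of free boundaries for the thin one-phase problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider minimizers of the thin one-phase energy in $\R^{n+1}$. We prove that for almost every boundary datum in an increasing family the free boundary is smooth if $n\le 4$, and has a singular set of dimension strictly less than $n-4$ otherwise. In all dimensions, we show that monotone solutions with graphical free boundary are smooth, with no Lipschitz assumption, and that every minimal cone is surrounded by a foliation of minimizers with smooth free boundaries. These results follow from a Harnack inequality for the distance between two ordered free boundaries, which requires no flatness and holds across singular points.
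\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the singularities of minimizers of the {\it thin one-phase} energy
\begin{equation}\label{E}
E(u,\Omega):=\int_\Omega|\nabla u|^2\,dX+\frac\pi2\,\cH^n(\{(x,0)\in\Omega: u(x,0)>0\}),
\end{equation}
where $X=(x,y)\in\R^n\times\R$. All domains are symmetric with respect to $\{y=0\}$, and all minimizers and solutions are non-negative and even in $y$. The free boundary is
$$F(u):=\p_{\R^n}\{u(\cdot,0)>0\}\cap\Omega .$$
The factor $\pi/2$ is a normalization which puts the Euler--Lagrange equation in the form
\begin{equation}\label{FB}
\begin{cases}
\Delta u=0 & \text{in }\Omega\setminus\{(x,0):u(x,0)=0\},\\[2pt]
\displaystyle\lim_{t\to0^+}t^{-1/2}u(x_0+t\nu,0)=1 & \text{for }x_0\in F(u).
\end{cases}
\end{equation}
Here $\nu$ is the unit normal to $F(u)$ at $x_0$, directed into the positive phase.

The problem goes back to Caffarelli, Roquejoffre and Sire \cite{CRS}. Flat free boundaries are smooth, by the work of De Silva and Roquejoffre \cite{DR} and of De Silva and Savin \cite{DS1,DS3}. In \cite{DS2}, De Silva and Savin showed that Lipschitz free boundaries are regular. They also bounded the singular set $\Sigma_u$ of a minimizer. If $n^*$ denotes the least $n$ for which there is a non-trivial minimal cone in $\R^{n+1}$, their argument gives
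$$\dim_{\cH}\Sigma_u\le n-n^*,\qquad n^*\ge3 .$$
The singular set was further studied in \cite{EKPSS}, and Fern\'andez-Real and Ros-Oton \cite{FR} excluded axially symmetric cones for $n\le5$.

For minimal surfaces it has been known since Hardt and Simon \cite{HS} that certain singularities disappear after a small change of the boundary data. Theorems of this kind were proved by Chodosh, Mantoulidis and Schulze \cite{CMS} in higher dimensions, by Figalli, Ros-Oton and Serra \cite{FRS} for the obstacle problem, and by Fern\'andez-Real and Yu \cite{FY1,FY2} for the classical one-phase problem. See also \cite{V} for nonlocal minimal surfaces. We know of no such result for the thin one-phase problem. Our main theorem provides one.

\begin{thm}\label{thm1}
Let $g_t\in H^{1/2}(\p B_1)$, $t\in[0,1]$, be non-negative even functions such that
$$g_t-g_s\ge(t-s)\varphi\qquad\text{for all }s<t,$$
for a fixed $\varphi\in L^2(\p B_1)$ with $\varphi\ge0$, $\varphi\not\equiv0$. There is $\gamma\in(0,1)$, depending only on $n$, such that for almost every $t$ the minimizer $u^t$ of $E$ in $B_1$ with boundary datum $g_t$ is unique, and:
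\begin{enumerate}
\item if $n\le n^*+1$, and in particular if $n\le4$, then $F(u^t)$ is a $C^\infty$ surface;
\item if $n\ge n^*+2$, then
$$\dim_{\cH}\Sigma_{u^t}\le n-n^*-1-\gamma\le n-4-\gamma .$$
\end{enumerate}
In case $(1)$ the set of exceptional $t$ has dimension at most $1/(1+\gamma)$, and it is countable if $n\le n^*$.
\end{thm}

For example one may take $g_t=g+t$ with $g\ge0$ arbitrary. The choice $g_t=(1+t)u$ leads to the following corollary.

\begin{cor}\label{cor1}
If $n\le n^*+1$, every minimizer in $B_2$ is a locally uniform limit in $B_1$ of minimizers with smooth free boundaries.
\end{cor}

Our second result concerns monotone solutions in any dimension. For these it removes the Lipschitz hypothesis from the regularity theorem of \cite{DS2}. It is the thin counterpart of the gradient bounds of Bombieri, De Giorgi and Miranda \cite{BDM} and of De Silva and Jerison \cite{DJ}. Entire graphical solutions were classified in low dimensions by Engelstein, Fern\'andez-Real and Yu \cite{EFY}. We write
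$$\bar X:=\tfrac12e_{n+1}.$$

\begin{thm}\label{thm2}
Let $u$ be a viscosity solution to \eqref{FB} in $B_2$ with $0\in F(u)$. Suppose that $u$ is non-decreasing in $x_n$ and not independent of $x_n$. Assume that $u$ is a minimizer, or that $F(u)$ contains no segment parallel to $e_n$. Then $F(u)$ is a $C^\infty$ surface and
$$\nu\cdot e_n\ge c(n)\,\frac{\p_nu(\bar X)}{1+u(\bar X)}>0\qquad\text{on }F(u)\cap B_{1/8}.$$
\end{thm}

We also construct a Hardt--Simon foliation for every minimal cone, with no assumption on its singular set. The corresponding results are due to \cite{HS,W} for minimal surfaces and to \cite{DJS,ESV} for the classical one-phase problem.

\begin{thm}\label{thm3}
Let $U$ be a minimal cone in $\R^{n+1}$. There are minimizers $\underline u\le U\le\overline u$ in $\R^{n+1}$ whose blow-downs converge to $U$ and whose free boundaries are $C^\infty$ and disjoint from $F(U)$. Each open ray from the origin in $\R^n\setminus F(U)$ crosses $F(\underline u)\cup F(\overline u)$ exactly once, transversally. Thus the dilations of these two surfaces foliate $\R^n\setminus F(U)$.
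\end{thm}

The three theorems rest on the following estimate. It says that a gap between two ordered solutions at one interior point separates their free boundaries by a proportional amount.

\begin{thm}[Harnack inequality]\label{harnack}
Let $u\le v$ be viscosity solutions to \eqref{FB} in $B_1$ with $F(u)\cap F(v)=\emptyset$. Assume that for some $M>0$ and $\eps\in(0,1]$,
$$\|u\|_{C^{1/2}(B_1)}\le M,\qquad (v-u)(\bar X)\ge\eps M .$$
Then
$$u(x+h,y)\le v(x,y)\quad\text{in }B_{1/8},\qquad\text{for all }h\in\R^n,\ |h|\le c(n)\,\eps .$$
\end{thm}

For distinct ordered minimizers the free boundaries are automatically disjoint (Proposition \ref{smp}). The Harnack inequality of \cite{DR} applies to solutions close to the trivial one, whereas Theorem \ref{harnack} makes no assumption on the geometry of $F(u)$.

For the classical one-phase problem, estimates of this type come from Caffarelli's sup-convolutions over balls of variable radius \cite{C}. It was observed in \cite{DS2} that his method does not seem to carry over to the thin problem. The balls must be horizontal, and varying their radius dilates the $x$ variables but not $y$. This creates an error of size $|D^2u|\sim|y|^{-3/2}$, which is of the same order as the equation. Our remedy is to dilate $y$ as well, by a factor that depends on the point chosen in the ball. The resulting change of variables is conformal to first order on $\{y=0\}$, and the error drops to $|y|^{-1/2}$. It can then be absorbed by a multiple of $|y|^{3/2}$, which fits below $v-u$.

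Near a singular point of $u$ the Harnack inequality improves the separation by a fixed factor at every scale. This yields a superlinear estimate (Theorem \ref{sep}) without any analysis of the linearized problem on singular cones. From there we follow the scheme of \cite{FRS,CMS,FY1}. We do not determine $n^*$, and our exponent $\gamma$ is not explicit.

Section 2 contains the background on viscosity solutions, and Section 3 the proof of Theorem \ref{harnack}. In Section 4 we study ordered pairs of minimizers. Theorem \ref{thm1} and its corollary are proved in Section 5, and Theorems \ref{thm2} and \ref{thm3} in Section 6.

\section{Viscosity Solutions}

Here we fix the notation, quote the facts about viscosity solutions that we need, and derive three simple consequences.

\subsection{Notation.}
The letters $c,C$ stand for positive constants depending only on $n$, unless another dependence is indicated. We call such constants universal. We identify $\R^n$ with $\{y=0\}$ and set
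$$B_r^+:=B_r\cap\{y>0\},\qquad \cB_r:=B_r\cap\{y=0\}.$$
For a continuous function $u\ge0$ we let
$$Z(u):=\{x:u(x,0)=0\},\qquad P(u):=\{x:u(x,0)>0\}.$$
Both \eqref{E} and \eqref{FB} are invariant under the rescalings
$$u_{x_0,r}(X):=r^{-1/2}u(x_0+rX),\qquad u_r:=u_{0,r}.$$
The trivial solution is $U_0(X):=\mathrm{Re}\sqrt{x_n+i|y|}$. Note that $U_0\ge|y|/2$ in $B_1$.

\subsection{Definition and known results.}

\begin{defn}
A continuous even function $\psi\ge0$ is a {\it strict comparison subsolution} if it is $C^2$ and subharmonic outside $Z(\psi)$, the set $F(\psi)$ is a $C^2$ surface, and the limit in \eqref{FB} is larger than $1$ on $F(\psi)$. Strict comparison supersolutions are superharmonic outside $Z(\psi)$, with the limit smaller than $1$.

A continuous even function $u\ge0$ is a {\it viscosity solution} to \eqref{FB} if it is harmonic outside $Z(u)$, and no locally defined strict comparison subsolution (supersolution) touches it from below (above) at a point of $F(u)$.
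\end{defn}

We use the following results. For (a) and (b) see \cite[Lemmas 2.5 and 2.1]{DS2}. Part (c) is \cite[Theorem 1.2]{DS2} combined with \cite{DS3}.

\begin{thm}\label{known}
{\rm(a)} If $u$ is a viscosity solution in $B_2$ and $0\in F(u)$, then
$$u(x,0)\le C|x|^{1/2}\ \text{ in }\cB_1,\qquad \|u\|_{C^{1/2}(B_1)}\le C(1+u(e_{n+1})).$$

{\rm(b)} Let $u$ be a viscosity solution near $0\in F(u)$. If $\cB_\rho(\rho e_n)\subset P(u)$ for some $\rho>0$, then $u=\alpha U_0+o(|X|^{1/2})$ with $\alpha>0$. If $\cB_\rho(-\rho e_n)\subset Z(u)$, the same expansion holds with $\alpha\ge0$.

{\rm(c)} If the free boundary of a viscosity solution is a Lipschitz graph, then it is $C^\infty$.
\end{thm}

Part (a) gives universal bounds at small scales.

\begin{lem}\label{unif}
There is a universal $M_0$ with the following property. If $u\le K$ is a viscosity solution in $B_1$ and $0\in F(u)$, then
$$\|u_r\|_{C^{1/2}(B_2)}\le M_0\qquad\text{for all }r\le r_0(n,K).$$
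\end{lem}

\begin{proof}
We have $u(x,0)\le C|x|^{1/2}$ in $\cB_{1/2}$. The Poisson extension of $|x|^{1/2}$ to $\{y>0\}$ is homogeneous of degree $1/2$. The maximum principle in $B_{1/2}^+$ therefore gives $u(re_{n+1})\le Cr^{1/2}+CKr$ for $r\le1/4$. Now apply Theorem \ref{known}(a) to $u_{2r}$.
\end{proof}

\subsection{Harmonic functions in slit domains.}
The next lemma is a version of a well-known tool from the thin obstacle problem \cite{ACS}. No regularity of the slit is needed.

\begin{lem}\label{pos}
There is a universal $c_0>0$ with the following property. Let $Z\subset\cB_1$ be relatively closed, and let $w\in C(B_1)$ be even and harmonic in $B_1\setminus Z$. If
$$w\ge0\ \text{ on }Z,\qquad w\ge|y|-c_0\ \text{ in }B_1,$$
then $w\ge|y|/2$ in $B_{1/2}$.
\end{lem}

\begin{proof}
Let $x_0\in\cB_{3/4}$, $\rho=1/8$ and $\ell=\rho/\sqrt{2n}$. In the cylinder $\{|x-x_0|\le\rho,\ |y|\le\ell\}$ consider the harmonic polynomial
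$$q:=2c_0\rho^{-2}\big(|x-x_0|^2-ny^2\big).$$
We have $q\ge c_0$ on the lateral boundary, $q\ge-c_0$ on $\{|y|=\ell\}$, and $q\ge0$ on $Z$. If $2c_0\le\ell$, then $w+q\ge0$ on these three sets, hence in the whole cylinder. Thus $w(x_0,0)\ge0$.

Now $w-y$ is harmonic in $B_{3/4}^+$, bounded below by $-c_0$, and non-negative on $\cB_{3/4}$. Hence $w-y\ge-Cc_0y$ in $B_{1/2}^+$, and we take $c_0$ small.
\end{proof}

\begin{cor}\label{gap}
Let $u,w\in C(B_1)$ be non-negative, even, and harmonic in $B_1\setminus Z(u)$. If $u\le M$ and $w(\bar X)\ge\eps M>0$, then
$$w\ge c\,\eps\,(u+M|y|)\qquad\text{in }B_{3/8}.$$
\end{cor}

\begin{proof}
The Harnack inequality and the Hopf lemma in $B_1^+$ give $w\ge c_1\eps M|y|$ in $B_{3/4}$. Let $\kappa=\frac34c_0c_1\eps$. Lemma \ref{pos} applies to
$$\frac{4}{3c_1\eps M}\,(w-\kappa u)\big(\tfrac34X\big),$$
and shows that $w-\kappa u\ge\frac12c_1\eps M|y|$ in $B_{3/8}$.
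\end{proof}

Lemma \ref{pos} also gives the free boundary condition at points with a tangent ball.

\begin{lem}\label{slope}
In Theorem \ref{known}{\rm(b)} we have $\alpha\le1$ if the ball lies in $P(u)$, and $\alpha\ge1$ if it lies in $Z(u)$.
\end{lem}

\begin{proof}
Let $\cB$ be the ball. Choose a M\"obius transformation $\Psi$ of $\R^{n+1}$ which commutes with the reflection in $y$, satisfies $\Psi(0)=0$ and $D\Psi(0)=I$, and maps $\p\cB$ to $\{x_n=y=0\}$. Let $|\Psi'|$ be its conformal factor, and define near $0$ the Kelvin transform
$$\psi:=|\Psi'|^{\frac{n-1}2}\,U_0\circ\Psi=U_0+o(|X|^{1/2}).$$
It is harmonic outside $Z(\psi)$, and $F(\psi)=\p\cB$. For $\psi$ the limit in \eqref{FB} is $|\Psi'|^{n/2}$, which is continuous and equals $1$ at $0$.

Suppose that $\cB\subset P(u)$ and $\alpha>1$, and fix $\alpha'\in(1,\alpha)$. Near $0$ the function $w=u-\alpha'\psi$ is harmonic outside $Z(\psi)$ and non-negative on $Z(\psi)$. As $r\to0$, its rescalings $w_r$ converge uniformly in $B_1$ to $(\alpha-\alpha')U_0\ge(\alpha-\alpha')|y|/2$. By Lemma \ref{pos}, $w\ge0$ near $0$. So the strict subsolution $\alpha'\psi$ touches $u$ from below at $0$, which is impossible.

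If $\cB\subset Z(u)$ and $\alpha<\alpha'<1$, we argue in the same way with $w=\alpha'\psi-u$. This function is harmonic outside $Z(u)$ and non-negative on $Z(u)$.
\end{proof}

\section{Harnack Inequality}

This section contains the proof of Theorem \ref{harnack}. We begin with the deformations used in the sliding argument.

Fix $\zeta\in C^\infty(\R^n)$ with $0\le\zeta\le1$, $\{\zeta>0\}=\cB_{1/4}$ and $\zeta=1$ in $\cB_{1/8}$. Let $\eta:=\zeta^3$, so that
\begin{equation}\label{eta}
|D^j\eta|\le C\zeta^{3-j},\qquad 0\le j\le3 .
\end{equation}
For $h\in\R^n$ with $|h|\le c$ define
\begin{align*}
\lambda(x,h)&:=\big(1+2h\cdot\nabla\eta(x)+|h|^2|\nabla\eta(x)|^2\big)^{1/2},\\
T_h(x,y)&:=\big(x+\eta(x)h,\ \lambda(x,h)\,y\big).
\end{align*}
We work in the cylinder
$$Q:=\{|x|\le1/4,\ |y|\le1/4\}\subset B_{3/8}.$$
For $c$ small, $1/2\le\lambda\le2$ and $T_h(Q)\subset B_{1/2}$. The map $T_h$ is the identity on $\{|x|=1/4\}$, and it is the translation by $h$ in $B_{1/8}$.

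The next lemma explains the choice of $\lambda$. The idea of letting $h$ rotate with $x$ is Caffarelli's \cite{C}.

\begin{lem}\label{key}
Let $u$ be harmonic in $B_1^+$ with $\|u\|_{C^{1/2}(B_1^+)}\le M$. Let $X_0=(x_0,y_0)$ be an interior point of $Q$ with $y_0>0$, and let $0<|h_0|\le c$. There is a smooth function $h(x)$, defined near $x_0$, with $h(x_0)=h_0$ and $|h(x)|\equiv|h_0|$, such that the map $T(x,y):=T_{h(x)}(x,y)$ satisfies
$$|\Delta(u\circ T)(X_0)|\le CM|h_0|\,y_0^{-1/2}.$$
\end{lem}

\begin{proof}
Write $\zeta_0=\zeta(x_0)>0$ and
$$\nu:=\frac{h_0}{|h_0|},\qquad a:=\nu+|h_0|\nabla\eta(x_0),\qquad\lambda_0:=\lambda(x_0,h_0)=|a| .$$
Choose an orthogonal matrix $O$ with $Oa=\lambda_0\nu$ and $|O-I|\le C|h_0||\nabla\eta(x_0)|$. Set
$$L:=\frac{\lambda_0O-I-h_0\,\nabla\eta(x_0)^T}{|h_0|\,\eta(x_0)} .$$
We have $\nu^T(\lambda_0O)=a^T=\nu^T(I+h_0\nabla\eta(x_0)^T)$, so $\nu^TL=0$. Also $|L|\le C/\zeta_0$, by \eqref{eta}. Define
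$$h(x):=|h_0|\,\frac{\nu+L(x-x_0)}{|\nu+L(x-x_0)|}.$$
Since $\nu^TL=0$, we get $Dh(x_0)=|h_0|L$. Therefore
\begin{equation}\label{conf}
D\big(x+\eta(x)h(x)\big)=\lambda_0O\qquad\text{at }x_0 .
\end{equation}

Next, $|D^jh(x_0)|\le C|h_0|\zeta_0^{-j}$ for $j\le2$. By \eqref{eta}, the first and second derivatives of $\eta h$ and of $h\cdot\nabla\eta$ at $x_0$ are bounded by $C|h_0|$. As $|h|$ is constant, the same is true for $\tilde\lambda(x):=\lambda(x,h(x))$. Hence
$$|\Delta T(X_0)|\le C|h_0| .$$
Moreover, by \eqref{conf},
$$DT(X_0)=\begin{pmatrix}\lambda_0O&0\\ y_0\nabla\tilde\lambda(x_0)^T&\lambda_0\end{pmatrix},\qquad\text{so}\qquad
\big|DT\,DT^T(X_0)-\lambda_0^2I\big|\le C|h_0|y_0 .$$
At the point $T(X_0)$ we have $\Delta u=0$, and interior estimates give
$$|\nabla u|\le CMy_0^{-1/2},\qquad|D^2u|\le CMy_0^{-3/2}.$$
The lemma now follows from the chain rule
$$\Delta(u\circ T)=\mathrm{tr}\big(D^2u\,DT\,DT^T\big)+\nabla u\cdot\Delta T .\qedhere$$
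\end{proof}

\begin{proof}[Proof of Theorem \ref{harnack}]
Since $Z(v)\subset Z(u)$, Corollary \ref{gap} applies to $w=v-u$. It gives
$$v\ge(1+\kappa)u+\kappa M|y|\quad\text{in }Q,\qquad\kappa:=c\,\eps\le1 .$$
Let $\tau:=c_*\kappa$, with $c_*$ small and universal. For $X\in Q$ and $|h|\le\tau$ set
$$G(X,h):=v(X)-(1+\kappa)\,u(T_hX)-\frac{\kappa M}4\big(|y|+|y|^{3/2}\big).$$
Then
\begin{equation}\label{G0}
G(X,0)\ge\tfrac12\kappa M|y|\qquad\text{in }Q .
\end{equation}
It suffices to show that $G\ge0$, because $T_hX=X+h$ in $B_{1/8}$. For $t\le\tau$ consider the condition
\begin{equation}\label{Zt}
u(x+\eta(x)h,0)=0\qquad\text{for all }x\in Z(v)\cap\cB_{1/4},\ |h|\le t .
\end{equation}

\smallskip
{\it Step 1. If \eqref{Zt} holds, then $G\ge0$ on $Q\times\{|h|\le t\}$.}

Suppose that $G$ has a negative minimum on this set at $(X_0,h_0)$. By evenness we may assume $y_0\ge0$. By \eqref{G0}, $h_0\ne0$ and $|x_0|<1/4$. There are three cases.

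If $y_0=1/4$, then \eqref{G0} and the interior gradient estimate give
$$G(X_0,h_0)\ge\tfrac18\kappa M-CM\tau>0,$$
a contradiction.

If $y_0=0$, then $u(T_{h_0}X_0)>0$ because $G(X_0,h_0)<0$. By \eqref{Zt} also $v(X_0)>0$. Thus $v$ and $u\circ T_{h_0}$ are smooth near $X_0$ and even in $y$. The function $y\mapsto G((x_0,y),h_0)$ then has right derivative $-\kappa M/4$ at $0$, which contradicts minimality.

If $0<y_0<1/4$, let $h(x)$ be given by Lemma \ref{key}. The function $X\mapsto G(X,h(x))$ has a local minimum at $X_0$. But its Laplacian there is at most
$$\big(C\tau-\tfrac3{16}\kappa\big)My_0^{-1/2}<0 .$$
This completes Step 1.

\smallskip
{\it Step 2. Condition \eqref{Zt} holds for $t=\tau$.}

We may assume that $P(u)$ and $Z(v)\cap\cB_{1/4}$ are non-empty. Since $u\le v$ and $F(u)\cap F(v)=\emptyset$, the function $d(x):=\mathrm{dist}(x,P(u))$ is positive on the compact set $Z(v)\cap\overline\cB_{1/4}$. As $\eta=0$ on $\p\cB_{1/4}$, the minimum
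$$t:=\min_{Z(v)\cap\cB_{1/4}}\frac d\eta$$
is positive and is attained at some $x_0\in\cB_{1/4}$. If $t>\tau$ we are done, so suppose that $t\le\tau$. Then \eqref{Zt} holds for this $t$, and there is $h_0$ with
$$|h_0|=t,\qquad x_1:=x_0+\eta(x_0)h_0\in F(u).$$
Let $\nu=h_0/t$ and $a=\nu+t\nabla\eta(x_0)$.

The ball of center $x_0$ and radius $t\eta(x_0)$ lies in $Z(u)$, and its outer normal at $x_1$ is $\nu$. By Lemma \ref{slope},
\begin{equation}\label{expu}
u(x,0)=\alpha\sqrt{((x-x_1)\cdot\nu)^+}+o(|x-x_1|^{1/2}),\qquad\alpha\ge1 .
\end{equation}
On the open set $\{x:|x-x_1|<t\eta(x)\}$ we have $d<t\eta$, so this set lies in $P(v)$. Its boundary contains $x_0$ and is smooth near $x_0$, with inner normal $a/|a|$. Hence $x_0\in F(v)$, and Lemma \ref{slope} gives, for $x(s):=x_0+sa/|a|$ and $s\to0^+$,
\begin{equation}\label{expv}
v(x(s),0)=\beta\sqrt s+o(\sqrt s),\qquad\beta\le1 .
\end{equation}
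Finally,
$$\big(x(s)+\eta(x(s))h_0-x_1\big)\cdot\nu=|a|s+O(s^2).$$
By Step 1, $G((x(s),0),h_0)\ge0$. We insert \eqref{expu} and \eqref{expv} and let $s\to0$, to find
$$1\ge\beta\ge(1+\kappa)\,\alpha\sqrt{|a|}\ge(1+\kappa)(1-C\tau).$$
This is false if $c_*$ is small. Step 2 is proved, and the theorem follows from Step 1.
\end{proof}

\section{Ordered Minimizers}

We now turn to minimizers. After recalling their basic properties we prove a strong maximum principle, and then the superlinear separation estimate at singular points.

A {\it minimal cone} is a minimizer $U$ in $\R^{n+1}$ which is homogeneous of degree $1/2$ and has $0\in F(U)$. It is {\it trivial} if it is a rotation of $U_0$. A point of $F(u)$ is {\it regular} if some blow-up at that point is trivial. The remaining points of $F(u)$ form the singular set $\Sigma_u$.

The facts below are contained in Sections 3--5 of \cite{DS2}; see also \cite{CRS,AP}.

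\begin{thm}\label{min}
{\rm(a)} Minimizers are subharmonic, and they are viscosity solutions to \eqref{FB}. Near a regular point $F(u)$ is $C^{2,\alpha}$, and hence $C^\infty$ by \cite{DS3}.

{\rm(b)} For $x_0\in F(u)$ the Weiss energy
$$\Phi_u(x_0,r):=r^{-n}E(u,B_r(x_0))-\frac12r^{-n-1}\int_{\p B_r(x_0)}u^2$$
is non-decreasing in $r$ and has a finite limit as $r\to0$. It is constant only if $u$ is homogeneous of degree $1/2$ about $x_0$. Blow-ups at $x_0$ are minimal cones.

{\rm(c)} A locally bounded sequence of minimizers has a subsequence $u_k$ which converges locally uniformly to a minimizer $u$. The free boundaries converge locally in the Hausdorff distance, and the Weiss energies converge. Each compact subset of the interior of $Z(u)$ lies in $Z(u_k)$ for large $k$. Interior limits of singular points of $u_k$ are singular points of $u$.

{\rm(d)} A minimal cone in $\R^{n+1}$ which is constant along a $k$-dimensional subspace of $\R^n$ defines a minimal cone in $\R^{n-k+1}$. Minimal cones are trivial for $n\le2$.
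\end{thm}

\begin{prop}[Strong maximum principle]\label{smp}
Let $u\le v$ be minimizers in $B_1$ with $u\not\equiv v$. Then $F(u)\cap F(v)=\emptyset$.
\end{prop}

\begin{proof}
The harmonic function $v-u$ is positive in $B_1^+$. Suppose that $x_0\in F(u)\cap F(v)$. By Corollary \ref{gap}, $v\ge(1+\kappa)u$ near $x_0$ for some $\kappa>0$. Blowing up both functions along the same sequence, we find minimal cones $V\ge(1+\kappa)U$.

Let $k>1$ be the largest number with $V\ge kU$. If $V-kU$ were positive at $\bar X$, then Corollary \ref{gap} and homogeneity would allow us to increase $k$. Hence $V=kU$. Take a ball in $P(U)$ which touches $F(U)$ at some point. By Theorem \ref{known}(b), the blow-ups of $U$ and $V$ at that point are, up to a rotation, $\alpha U_0$ and $k\alpha U_0$ with $\alpha>0$. They cannot both solve \eqref{FB}.
\end{proof}

Thus Theorem \ref{harnack} applies to any two distinct ordered minimizers.

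\begin{defn}
We say that $v$ is {\it $\delta$-above} $u$ in $B_r$ if $u(x+h,y)\le v(x,y)$ in $B_r$ for all $h\in\R^n$ with $|h|\le\delta$.
\end{defn}

At a singular point no single translation of $u$ is the largest one everywhere. As a result the separation improves when we pass to a smaller ball.

\begin{lem}[Improvement of separation]\label{improve}
There are universal $\delta_0,\theta\in(0,1)$ with the following property. Let $u$ be a minimizer in $B_2$ with $0\in\Sigma_u$ and $\|u\|_{C^{1/2}(B_2)}\le M_0$, and let $v$ be a minimizer in $B_1$. If $v$ is $\delta$-above $u$ in $B_1$ and $0<\delta\le\delta_0$, then $v$ is $(1+\theta)\delta$-above $u$ in $B_{1/8}$.
\end{lem}

\begin{proof}
Let $A:=\overline B_{1/4}(\bar X)$. We claim that for some universal $c_2>0$,
\begin{equation}\label{turn}
\max_A\big(|\nabla_xu|-e\cdot\nabla_xu\big)\ge c_2\qquad\text{for all }e\in\R^n,\ |e|\le1 .
\end{equation}
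Otherwise Theorem \ref{min}(c) produces a minimizer $u_*$ in $B_2$ with $0\in\Sigma_{u_*}$, and a vector $e$ with $|e|\le1$, such that $|\nabla_xu_*|=e\cdot\nabla_xu_*$ in $A$. Then $\nabla_xu_*$ is parallel to a fixed unit vector in $A$, and by analyticity in all of $B_2^+$. So $u_*$ depends on only one horizontal variable. By Theorem \ref{min}(d) its blow-ups at $0$ are trivial, a contradiction.

Fix $h$ with $|h|\le\delta$. Let $Y\in A$ be a point where the maximum in \eqref{turn} is attained for $e=h/\delta$, and let $h':=\delta\nabla_xu(Y)/|\nabla_xu(Y)|$. For $\delta_0$ small,
$$v(Y)-u(Y+h)\ge u(Y+h')-u(Y+h)\ge c_2\delta-C\delta^2\ge c_2\delta/2 .$$
The function $v-u(\cdot+h)$ is non-negative and harmonic in $B_1^+$, so it is at least $c\delta$ at $\bar X$. By Proposition \ref{smp} and Theorem \ref{harnack}, $v$ is $\theta\delta$-above $u(\cdot+h)$ in $B_{1/8}$, with $\theta$ universal. Since $h$ was arbitrary, the lemma follows.
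\end{proof}

We define the exponent $\gamma\in(0,1)$ by $8^\gamma=1+\theta$.

\begin{thm}[Separation at singular points]\label{sep}
Let $u\le v\le K$ be minimizers in $B_1$ with $0\in\Sigma_u$. Then
$$(v-u)(\bar X)\le C(n,K)\,|z|^{1+\gamma}\qquad\text{for every }z\in Z(v).$$
\end{thm}

\begin{proof}
In this proof constants may depend on $K$. Assume that $\sigma:=(v-u)(\bar X)>0$. Let $r_0$ be as in Lemma \ref{unif}, and let $r_k:=8^{-k}r_0$.

The Harnack inequality for harmonic functions gives $(v-u)(r_0\bar X)\ge c\sigma$. By Theorem \ref{harnack} applied to $u_{r_0}\le v_{r_0}$, the function $v$ is $\delta_1$-above $u$ in $B_{r_1}$, where $\delta_1=c\sigma$. Since $\sigma\le K$, we may decrease $c$ so that $\delta_1\le\delta_0r_1$.

For $k\ge1$ let $\delta_k:=(1+\theta)^{k-1}\delta_1$, and let $m\ge2$ be the first index with $\delta_m>\delta_0r_m$. We apply Lemma \ref{improve} to $u_{r_k}$ and $v_{r_k}$ for $k=1,\dots,m-1$. It shows that $v$ is $\delta_m$-above $u$ in $B_{r_m}$. Since $0\in\overline{P(u)}$, it follows that $v>0$ in $\cB_{\delta_0r_m}$. Thus $|z|\ge\delta_0r_m$.

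On the other hand, the inequality $\delta_{m-1}\le\delta_0r_{m-1}$ gives
$$\sigma\le C(1+\theta)^{-m}8^{-m}\le Cr_m^{1+\gamma}\le C|z|^{1+\gamma}.\qedhere$$
\end{proof}

We close the section with two standard cut-and-paste facts.

\begin{lem}\label{order}
Let $u,u'$ minimize $E$ in $B_1$ with boundary data $g\le g'$. Then $u\le u'$ or $u'\le u$. If $g\ne g'$, then $u\le u'$ and
$$(u'-u)(\bar X)\ge c\int_{\p B_1}|y|\,(g'-g).$$
\end{lem}

\begin{proof}
The energies of $\min\{u,u'\}$ and $\max\{u,u'\}$ add up to $E(u,B_1)+E(u',B_1)$, so both functions are minimizers. Hence $(u-u')^+=u-\min\{u,u'\}$ is harmonic in $B_1^+$. It is therefore either zero or everywhere positive there, and the second case forces $g=g'$.

If $u\le u'$, the Poisson formula in $B_r^+$ gives
$$(u'-u)(\bar X)\ge c\int_{\p B_r}|y|(u'-u),\qquad 3/4<r<1 .$$
We conclude by letting $r\to1$.
\end{proof}

\begin{lem}\label{conv}
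Let $u$ be a minimizer in $B_2$, and let $u^t$ minimize $E$ in $B_1$ with boundary datum $(1+t)u$. Then $u^t\to u$ locally uniformly in $B_1$ as $t\to0$.
\end{lem}

\begin{proof}
The $u^t$ are bounded in $H^1(B_1)$ and subharmonic. Along a subsequence they converge weakly and locally uniformly to a function $u^0$ with the same trace as $u$. Moreover,
$$E(u^0,B_1)\le\lim_{t\to0}E((1+t)u,B_1)=E(u,B_1).$$
So the extension of $u^0$ by $u$ is a minimizer in $B_2$. It is harmonic in $B_2^+$ and equals $u$ outside $B_1$. Hence $u^0=u$.
\end{proof}

\section{Generic Regularity}

To prove Theorem \ref{thm1} we first show that the singular points of a whole ordered family obey the same dimension bound as those of a single minimizer. Statements of this type appear in \cite{FRS,CMS,FY1}.

\begin{prop}\label{total}
Let $n\ge n^*$, and let $\mathcal U$ be a totally ordered, locally uniformly bounded family of minimizers in $B_1$. Then
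$$\cS:=\bigcup_{u\in\mathcal U}\Sigma_u$$
has Hausdorff dimension at most $n-n^*$. If $n=n^*$, then $\cS$ is countable.
\end{prop}

\begin{proof}
Let $m=n-n^*$. By Proposition \ref{smp}, each $x\in\cS$ is singular for exactly one member of $\mathcal U$, which we call $u[x]$. Fix $R<1$. For $\sigma>0$ and $0<\rho<1-R$ define
$$\cS(\sigma,\rho):=\{x\in\cS\cap\cB_R:\ \Phi_{u[x]}(x,\rho)-\Phi_{u[x]}(x,0^+)\le\sigma\}.$$
For each fixed $\sigma$, countably many of these sets cover $\cS\cap\cB_R$.

\smallskip
{\it Claim. For every $\eps\in(0,1/2)$ there is $\sigma>0$ with the following property. If $x\in\cS(\sigma,\rho)$ and $r\le\sigma\rho$, then $\cS(\sigma,\rho)\cap\cB_r(x)$ lies within distance $\eps r$ of an $m$-dimensional plane through $x$.}

\smallskip
Suppose that this fails for $\sigma_k\to0$ and some $\rho_k$, $x_k$, $r_k$. By Lemma \ref{unif} and Theorem \ref{min}(c), a subsequence of $u[x_k]_{x_k,r_k}$ converges to a minimizer $U$ in $\R^{n+1}$ with $0\in\Sigma_U$. Its Weiss energy at $0$ is constant, so $U$ is a non-trivial minimal cone. Let $H\subset\R^n$ be the subspace of directions along which $U$ is constant. By Theorem \ref{min}(d), $\dim H\le m$.

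Since the claim fails, there are points $x_k'\in\cS(\sigma_k,\rho_k)$ such that, along a subsequence,
$$(x_k'-x_k)/r_k\to z\notin H .$$
As before, $u[x_k']_{x_k',r_k}$ converges along a further subsequence to a non-trivial minimal cone $U'$. Because $\mathcal U$ is ordered, either $U\le U'(\cdot-z)$ or $U'\le U(\cdot+z)$.

Consider the first case. By homogeneity,
$$U\le U'(\cdot-sz)\qquad\text{for all }s>0 .$$
Letting $s\to0$ we get $U\le U'$, and then $U=U'$ by Proposition \ref{smp}. Hence $-\p_zU$ is a non-negative harmonic function in $\{y>0\}$. The minimizer $U(\cdot-sz)$ vanishes at $sz$, so Theorem \ref{sep} gives
$$U(\bar X-sz)-U(\bar X)\le C(U)\,s^{1+\gamma}\qquad\text{for small }s .$$
Thus $\p_zU$ vanishes at $\bar X$, and therefore identically. This contradicts $z\notin H$. The second case is the same with the roles of $U$ and $U'$ exchanged. The claim is proved.

\smallskip
By the claim, $\cS(\sigma,\rho)\cap\cB_r(x)$ can be covered by $C\eps^{-m}$ balls of radius $\eps r$ with centers in $\cS(\sigma,\rho)$. Given $s>m$, choose $\eps$ with $C\eps^{s-m}\le1/2$. Each time we refine a covering in this way, the sum of the $s$-th powers of the radii is at least halved. Hence $\cH^s(\cS(\sigma,\rho))=0$ for every $\rho$, and $\cH^s(\cS\cap\cB_R)=0$.

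If $m=0$, the claim shows that all points of $\cS(\sigma,\rho)$ are isolated, so $\cS$ is countable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\mathcal U$ be the set of all minimizers with boundary datum $g_t$ for some $t\in[0,1]$. They are bounded above by the harmonic extension of $g_1$. By Lemma \ref{order}, $\mathcal U$ is totally ordered. Moreover, if $u,u'$ have data $g_s,g_t$ with $s<t$, then
\begin{equation}\label{speed}
u\le u',\qquad(u'-u)(\bar X)\ge c(\varphi)\,(t-s).
\end{equation}

If $g_t$ has two different minimizers, their values at $\bar X$ are the endpoints of a non-trivial interval. By \eqref{speed} these intervals are disjoint for different $t$. So uniqueness fails for at most countably many $t$.

If $n<n^*$ there are no singular points. Assume $n\ge n^*$, and let $\cS$ be as in Proposition \ref{total}. For $x\in\cS$ let $\mathbf t(x)$ be the parameter of the minimizer $u[x]$.

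Fix $R<1$ and $\rho=(1-R)/2$. Let $x,x'\in\cS\cap\cB_R$ with $|x-x'|<\rho$ and $\mathbf t(x)<\mathbf t(x')$. We apply Theorem \ref{sep} to $u[x]\le u[x']$ in $B_\rho(x)$. Together with \eqref{speed} and the Harnack inequality in $B_1^+$, it gives
\begin{equation}\label{holder}
|\mathbf t(x')-\mathbf t(x)|\le C|x-x'|^{1+\gamma}.
\end{equation}
Here and below $C$ depends on $R$ and on the data.

Let $s>n-n^*$, so that $\cH^s(\cS)=0$. For each $k$ we can write $\cS\cap\cB_R$ as a countable union of sets $A_i$ of diameter at most $r_i<\rho$, with $\sum r_i^s\le2^{-k}$. By \eqref{holder}, $\mathbf t(A_i)$ lies in an interval $I_i$ of length $Cr_i^{1+\gamma}$. Since $k$ and $R$ are arbitrary,
$$\cH^{s/(1+\gamma)}(\mathbf t(\cS))=0 .$$
If $n\le n^*+1$, the set $\mathbf t(\cS)$ of parameters with a singular minimizer therefore has dimension at most $1/(1+\gamma)<1$. It is countable if $n=n^*$. This proves (1) and the last assertion of the theorem.

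If $n\ge n^*+2$, then $s>1+\gamma$. The function
$$f_k:=\sum_ir_i^{s-1-\gamma}\chi_{I_i}$$
has integral at most $C2^{-k}$, so $f_k(t)\to0$ for almost every $t$. The sets $A_i$ with $t\in I_i$ cover $\Sigma_{u^t}\cap\cB_R$. Hence
$$\cH^{s-1-\gamma}(\Sigma_{u^t}\cap\cB_R)=0\qquad\text{for almost every }t .$$
We obtain (2) by letting $s\downarrow n-n^*$ and $R\uparrow1$ along sequences.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
We may assume $u\not\equiv0$. Apply Theorem \ref{thm1} with $g_t=(1+t)u$, and then Lemma \ref{conv}.
\end{proof}

\section{Monotone Solutions and Minimal Cones}

In this last section we compare a solution with its own translations and dilations.

\begin{proof}[Proof of Theorem \ref{thm2}]
The harmonic function $\p_nu$ is positive in $B_2^+$. Let $\mu:=\p_nu(\bar X)$. By Theorem \ref{known}(a) and the Harnack inequality in $B_2^+$,
$$\|u\|_{C^{1/2}(B_1)}\le M:=C(1+u(\bar X)).$$
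For small $s>0$ the solution $v:=u(\cdot+se_n)$ satisfies $v\ge u$ in $B_1$ and $(v-u)(\bar X)\ge s\mu/2$.

The free boundaries of $u$ and $v$ are disjoint. For minimizers this is Proposition \ref{smp}. In the other case, if $x$ and $x+se_n$ were both in $F(u)$, then by monotonicity the segment joining them would lie in $F(u)$.

Theorem \ref{harnack} now gives
$$u(X+h)\le u(X+se_n)\quad\text{in }B_{1/8},\qquad\text{for }|h|\le cs\mu/M .$$
Letting $s\to0$ we obtain
$$\p_nu\ge\frac{c\mu}M\,|\nabla_xu|\qquad\text{in }B_{1/8}^+ .$$
By continuity, $u$ is non-decreasing in $B_{1/8}$ along every direction $e_n+\xi$ with $\xi\in\R^n$, $|\xi|\le c\mu/M$. Hence $F(u)\cap B_{1/8}$ is locally a Lipschitz graph, and it is $C^\infty$ by Theorem \ref{known}(c). Its normal satisfies $\nu\cdot(e_n+\xi)\ge0$ for all such $\xi$, that is, $\nu\cdot e_n\ge c\mu/M$. After rescaling, the same argument applies near every point of $F(u)$.
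\end{proof}

For the foliation we use the approximation by minimizers with data $(1+t)U$, as in \cite{DJS,ESV}. The smoothness of the leaves comes from Theorem \ref{sep}.

\begin{proof}[Proof of Theorem \ref{thm3}]
{\it Step 1. Monotonicity under dilations.}
For $0<|t|<1$ let $u=u^t$ minimize $E$ in $B_1$ with datum $(1+t)U$.

Suppose that $t>0$. Then $u\ge U$ by Lemma \ref{order}, and $0\notin F(u)$ by Proposition \ref{smp}. The function $w:=u-(1+t)U\in H^1_0(B_1)$ is harmonic outside $Z(U)$ and non-negative on $Z(U)$. So its negative part is subharmonic, and $w\ge0$. Also $w\not\equiv0$, because $0\notin F(u)$. Hence $w>0$ in $B_1^+$.

For $r<1$, the trace of $u_r=(1+t)U+w_r$ on $\p B_1$ lies above that of $u$ and differs from it. By Lemma \ref{order}, $u_r\ge u$ in $B_1$. It follows that $u_r(X)$ is non-increasing in $r$ as long as $r|X|<1$.

If $t<0$, then $u\le U$. We use $w:=(1+t)U-u$, which is harmonic outside $Z(u)$ and non-negative on $Z(u)$. The same argument shows that $u_r(X)$ is non-decreasing in $r$.

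\smallskip
{\it Step 2. The limit.}
By Lemma \ref{conv} and Theorem \ref{min}(c), the positive numbers $d_t:=\mathrm{dist}(0,F(u^t))$ tend to $0$ as $t\to0$. We rescale $u^t$ by $d_t$, and apply Lemma \ref{unif} at a free boundary point closest to the origin. Along sequences $t\to0^+$ and $t\to0^-$ we obtain minimizers $\overline u\ge U$ and $\underline u\le U$ in $\R^{n+1}$.

Let $u$ denote either of them. Then $\mathrm{dist}(0,F(u))=1$ and $u_r$ is monotone in $r\in(0,\infty)$. In particular $u\ne U$, so $F(u)\cap F(U)=\emptyset$. The function
$$\p_ru_r\big|_{r=1}=X\cdot\nabla u-\tfrac12u$$
is harmonic in $\{y>0\}$ and does not change sign. It is not identically zero, since $F(u)$ is not a cone. Hence it never vanishes in $\{y>0\}$.

\smallskip
{\it Step 3. Smoothness and transversality.}
Fix $x_0\in F(u)$; constants may now depend on $u$ and $x_0$. Let $r$ be close to $1$, on the side where $u_r\ge u$. By Step 2,
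$$(u_r-u)(x_0+\bar X)\ge c|1-r| .$$
Also $u_r$ vanishes at $x_0/r$, and $|x_0/r-x_0|\le C|1-r|$. If $x_0$ were singular, Theorem \ref{sep} in $B_1(x_0)$ would give $c|1-r|\le C|1-r|^{1+\gamma}$, which fails as $r\to1$. So $F(u)$ is smooth.

Theorem \ref{harnack} in $B_1(x_0)$ gives
$$\mathrm{dist}(x_0/r,P(u))\ge c|1-r| .$$
Hence the ray through $x_0$ is transversal to $F(u)$. It meets $F(u)$ at no other point, because $F(u)\cap F(u_r)=\emptyset$ for all $r\ne1$, by Proposition \ref{smp}.

\smallskip
{\it Step 4. Every ray is crossed.}
As $r\to\infty$, $u_r$ converges monotonically to a minimal cone lying on one side of $U$. By Proposition \ref{smp} this cone is $U$.

The set $\R^n\setminus F(U)$ is the union of $P(U)$ and the interior of $Z(U)$. Along a ray in the interior of $Z(U)$, the function $\overline u$ is positive near the origin, and by Theorem \ref{min}(c) it vanishes far from the origin. So this ray meets $F(\overline u)$. It does not meet $F(\underline u)$, since $\underline u\le U$. Along a ray in $P(U)$, the function $\underline u$ vanishes near the origin and is positive far from it, while $\overline u>0$. So this ray meets $F(\underline u)$ and not $F(\overline u)$.
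\end{proof}

\begin{thebibliography}{EKPSS}

\bibitem[AP]{AP} M. Allen, A. Petrosyan, {\it A two-phase problem with a lower-dimensional free boundary}, Interfaces Free Bound. 14 (2012).

\bibitem[ACS]{ACS} I. Athanasopoulos, L. A. Caffarelli, S. Salsa, {\it The structure of the free boundary for lower dimensional obstacle problems}, Amer. J. Math. 130 (2008).

\bibitem[BDM]{BDM} E. Bombieri, E. De Giorgi, M. Miranda, {\it Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche}, Arch. Rational Mech. Anal. 32 (1969).

\bibitem[C]{C} L. A. Caffarelli, {\it A Harnack inequality approach to the regularity of free boundaries. Part I: Lipschitz free boundaries are $C^{1,\alpha}$}, Rev. Mat. Iberoamericana 3 (1987).

\bibitem[CRS]{CRS} L. A. Caffarelli, J.-M. Roquejoffre, Y. Sire, {\it Variational problems with free boundaries for the fractional Laplacian}, J. Eur. Math. Soc. 12 (2010).

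\bibitem[CMS]{CMS} O. Chodosh, C. Mantoulidis, F. Schulze, {\it Improved generic regularity of codimension-1 minimizing integral currents}, Ars Inven. Anal. (2024).

\bibitem[DJ]{DJ} D. De Silva, D. Jerison, {\it A gradient bound for free boundary graphs}, Comm. Pure Appl. Math. 64 (2011).

\bibitem[DJS]{DJS} D. De Silva, D. Jerison, H. Shahgholian, {\it Inhomogeneous global minimizers to the one-phase free boundary problem}, Comm. Partial Differential Equations 47 (2022).

\bibitem[DR]{DR} D. De Silva, J.-M. Roquejoffre, {\it Regularity in a one-phase free boundary problem for the fractional Laplacian}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012).

\bibitem[DS1]{DS1} D. De Silva, O. Savin, {\it $C^{2,\alpha}$ regularity of flat free boundaries for the thin one-phase problem}, J. Differential Equations 253 (2012).

\bibitem[DS2]{DS2} D. De Silva, O. Savin, {\it Regularity of Lipschitz free boundaries for the thin one-phase problem}, J. Eur. Math. Soc. 17 (2015), 1293--1326. Numbering as in arXiv:1205.1755.

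\bibitem[DS3]{DS3} D. De Silva, O. Savin, {\it $C^\infty$ regularity of certain thin free boundaries}, Indiana Univ. Math. J. 64 (2015).

\bibitem[ESV]{ESV} N. Edelen, L. Spolaor, B. Velichkov, {\it A strong maximum principle for minimizers of the one-phase Bernoulli problem}, arXiv:2205.00401.

\bibitem[EFY]{EFY} M. Engelstein, X. Fern\'andez-Real, H. Yu, {\it Graphical solutions to one-phase free boundary problems}, arXiv:2212.08847.

\bibitem[EKPSS]{EKPSS} M. Engelstein, A. Kauranen, M. Prats, G. Sakellaris, Y. Sire, {\it Minimizers for the thin one-phase free boundary problem}, Comm. Pure Appl. Math. 74 (2021), 1971--2022.

\bibitem[FR]{FR} X. Fern\'andez-Real, X. Ros-Oton, {\it Stable cones in the thin one-phase problem}, arXiv:2009.11626.

\bibitem[FY1]{FY1} X. Fern\'andez-Real, H. Yu, {\it Generic properties in free boundary problems}, arXiv:2308.13209.

\bibitem[FY2]{FY2} X. Fern\'andez-Real, H. Yu, {\it Linearized equation and generic regularity in the Alt-Caffarelli problem}, preprint.

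\bibitem[FRS]{FRS} A. Figalli, X. Ros-Oton, J. Serra, {\it Generic regularity of free boundaries for the obstacle problem}, Publ. Math. IH\'ES 132 (2020).

\bibitem[HS]{HS} R. Hardt, L. Simon, {\it Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985).

\bibitem[V]{V} E. Valdinoci and coauthors, {\it Nonlocal minimal surfaces are generically unique, and smooth in one extra dimension}, preprint (2026), as cited in arXiv:2612.03721.

\bibitem[W]{W} Z. Wang, {\it Mean convex smoothing of mean convex cones}, Geom. Funct. Anal. 34 (2024).

\end{thebibliography}

\end{document}
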